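\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\rot{\mathop{\rm rot}\nolimits}
\def\Sch{\mathop{\rm Sch}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\def\id{\mathop{\rm id}\nolimits}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\mbox{\rule{1.2mm}{3mm}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Density of linearizable analytic circle diffeomorphisms\\
with a prescribed rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}
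\maketitle

\begin{abstract}
Let $f$ be a real analytic diffeomorphism of the circle
whose rotation number $\alpha$ is irrational.
By a theorem of Yoccoz, $f$ is a $C^{\infty}$-limit of conjugates
of the rotation by $\alpha$.
We study the corresponding problem in the analytic topology.
First, we show that $f$ is a uniform limit,
on a fixed complex neighbourhood of the circle,
of analytic conjugates of the rotation by $\alpha$.
No arithmetic condition is imposed.
It follows that the analytically linearizable diffeomorphisms are open and dense
among those of rotation number $\alpha$
if and only if $\alpha$ is a Brjuno number.
Second, we consider the univalent maps of a disc
with a fixed point of multiplier $e^{2\pi i\alpha}$.
We show that every local conjugacy class,
and in particular that of the rotation, is dense in this space.
\end{abstract}

\section{Introduction}

Let $\TT=\RR/\ZZ$ be the circle.
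Let $\alpha$ be an irrational number,
and let $T_{\alpha}(z)=z+\alpha$ be the rotation.
Let $\FF^{\omega}_{\alpha}$ denote the set of the orientation preserving
real analytic diffeomorphisms $f$ of $\TT$ whose rotation number $\rot(f)$ is $\alpha$.
An element $f\in\FF^{\omega}_{\alpha}$ is called linearizable if the equation
\[
 h\circ T_{\alpha}=f\circ h
\]
is solved by an orientation preserving real analytic diffeomorphism $h$.
Let $\OO^{\omega}_{\alpha}\subset\FF^{\omega}_{\alpha}$
denote the set of the linearizable elements.
We say that a sequence converges in the analytic sense
if its members extend holomorphically to a common neighbourhood of $\TT$ in $\CC/\ZZ$
and converge uniformly there.
The words ``open'' and ``dense'' refer to this convergence.

If $\alpha$ is Diophantine,
we have $\OO^{\omega}_{\alpha}=\FF^{\omega}_{\alpha}$
by the work of Arnold \cite{Arnold}, Herman \cite{Herman79} and Yoccoz \cite{Yoccoz84}.
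In \cite{Yoccoz02}, Yoccoz determined the set $\mathcal H$ of all $\alpha$
for which this equality holds.
It is strictly smaller than the set of the Brjuno numbers,
i.e., the numbers whose convergents $p_n/q_n$ satisfy
$\sum q_n^{-1}\log q_{n+1}<\infty$.

For $\alpha\notin\mathcal H$, we may still ask whether
$\OO^{\omega}_{\alpha}$ is dense in $\FF^{\omega}_{\alpha}$.
In the $C^{\infty}$-category, this density problem was solved affirmatively
for every $\alpha$ by Yoccoz \cite{Yoccoz95b}.
In \cite{AK}, Avila and Kocsard proved the linear counterpart,
namely, that smooth functions of mean zero are $C^{\infty}$-limits of coboundaries.
(See \cite{EFK} for a survey of the subject.)
To our knowledge, the density problem has remained open in the analytic category.

\begin{rem}
The analytic problem does not reduce to the smooth one.
We may of course replace the conjugacies $h_n$ in the theorem of Yoccoz with analytic ones.
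But we then have no control on the complex domains of
$h_n\circ T_{\alpha}\circ h_n^{-1}$.
\hfill\qed
\end{rem}

We shall prove the analytic density for every irrational $\alpha$.
We shall also prove a parallel result for holomorphic maps
with an irrationally indifferent fixed point.

\subsection{Circle diffeomorphisms}

\subsubsection{Univalent maps on annuli}

For $r>0$, we set $B(r):=\{z\in\CC/\ZZ\mid |\Im z|<r\}$.
Let $\UU(r)$ denote the set of the injective holomorphic maps
$B(r)\to\CC/\ZZ$ which restrict to orientation preserving diffeomorphisms of $\TT$.
Each element of $\FF^{\omega}_{\alpha}$ belongs to $\UU(r_0)$ for some $r_0>0$.

\subsubsection{Density of the linearizable diffeomorphisms}

The following is our main result.

\begin{thm}[Theorem \ref{thm;main}]
\label{thm;intro1}
Let $f\in\UU(r_0)$ with $\rot(f)=\alpha$, and let $0<r<r_0$.
Then, there exists a sequence $g_n\in\UU(r)\cap\OO^{\omega}_{\alpha}$
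which converges to $f$ uniformly on $B(r)$.
In particular, $\OO^{\omega}_{\alpha}$ is dense in $\FF^{\omega}_{\alpha}$.
\end{thm}

The same proof shows that $f$ is also a uniform limit on $B(r)$
of maps which are analytically conjugate on $\TT$
to the periodic rotations $T_{p_n/q_n}$.

Let us describe the proof.
We keep the first $n$ partial quotients of $\alpha$,
replace the others with $1$, and call the resulting number $\beta_n$.
A small translate $f_n$ of $f$ has rotation number $\beta_n$.
It has an invariant annulus, on which it is conjugate to $T_{\beta_n}$,
and this annulus sticks out of $B(r)$.
We show that the part which sticks out
contains an arc of an invariant curve whose length,
in the linearizing coordinate, is much larger than $1/q_n$
(Proposition \ref{prop;ring}).
We then bring the rotation number back to $\alpha$
by a quasiconformal modification of $f_n$,
supported in the sector of the annulus under this arc.
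Because $|\alpha-\beta_n|=O(q_n^{-2})$, the dilatation is small.
The modified map does not match with $f_n$ at the two ends of the sector,
but these ends are outside $B(r)$.

Several ingredients are classical.
Proposition \ref{prop;width} is a form of
the renormalization estimates of Yoccoz \cite{Yoccoz84,Yoccoz02};
we include a proof because we need it uniformly in the map.
The passage from an invariant curve to a circle diffeomorphism
through the exterior Riemann map is due to
Ghys \cite{Ghys} and Herman \cite{Herman85},
and it was developed by P\'erez-Marco \cite{PM}.
Approximation of the rotation number by numbers of bounded type
was used by Avila, Buff and Ch\'eritat \cite{ABC} to control Siegel discs.
For quasiconformal surgery in general, see \cite{DH,Shishikura}.
Our contribution is the localization of the surgery in a sector
which leaves the domain, together with the estimate which makes it small.

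\subsubsection{The Brjuno condition}

Once a linearizable approximation is available,
we can insert into it any map which is close to the rotation.

\begin{thm}[Theorem \ref{thm;insert}]
\label{thm;intro2}
Let $f$ and $r$ be as in Theorem {\rm\ref{thm;intro1}}.
Let $G_k\in\UU(r_0)$ be a sequence converging to $T_{\alpha}$ uniformly on $B(r_0)$.
Then, $f$ is a uniform limit on $B(r)$ of elements of $\UU(r)$
each of which is analytically conjugate on $\TT$ to some $G_k$.
\end{thm}

We recall two facts from the local theory.
If $\alpha$ is a Brjuno number and $a>0$,
any element of $\FF^{\omega}_{\alpha}$
which is sufficiently close to $T_{\alpha}$ on $B(a)$
is linearizable \cite{Risler,Yoccoz02}.
After a conjugation, this means that
$\OO^{\omega}_{\alpha}$ is open in $\FF^{\omega}_{\alpha}$.
If $\alpha$ is not a Brjuno number,
$\UU(a)\cap\FF^{\omega}_{\alpha}$ contains a non-linearizable element
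for every $a>0$ \cite{Yoccoz02}.
By the Koebe distortion theorem,
these elements converge to $T_{\alpha}$ on $B(r_0)$ when $a\to\infty$.
Hence, the two theorems imply the following.

\begin{cor}
If $\alpha$ is a Brjuno number,
$\OO^{\omega}_{\alpha}$ is open and dense in $\FF^{\omega}_{\alpha}$.
Otherwise, $\OO^{\omega}_{\alpha}$ and its complement are both dense
in $\FF^{\omega}_{\alpha}$.
\hfill\qed
\end{cor}

Thus, for a Brjuno number outside $\mathcal H$,
non-linearizable diffeomorphisms exist, but they are nowhere dense.

\subsection{Indifferent fixed points}

\subsubsection{Density of the conjugacy classes}

We set $\Delta(r):=\{\zeta\in\CC\mid|\zeta|<r\}$.
Let $\mathcal S_{\alpha}$ be the space of the injective holomorphic maps
$f:\Delta(1)\to\CC$ with $f(0)=0$ and $f'(0)=e^{2\pi i\alpha}$,
equipped with the topology of locally uniform convergence.
According to Siegel \cite{Siegel}, Brjuno \cite{Brjuno} and Yoccoz \cite{Yoccoz95a},
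all elements of $\mathcal S_{\alpha}$ are linearizable at $0$
if and only if $\alpha$ is a Brjuno number.

\begin{thm}[Corollary \ref{cor;germ}]
\label{thm;intro3}
Let $G$ be any holomorphic germ with $G(0)=0$ and $G'(0)=e^{2\pi i\alpha}$.
Then, the elements of $\mathcal S_{\alpha}$ whose germs at $0$ are
holomorphically conjugate to $G$ are dense in $\mathcal S_{\alpha}$.
In particular, the linearizable elements are dense.
\end{thm}

\subsubsection{Complement}

The injectivity cannot be omitted.
Suppose that $\alpha$ is not a Brjuno number,
and consider $e^{2\pi i\alpha}\zeta+\zeta^2$ on $\Delta(4)$.
Any nearby holomorphic map $g$ has a quadratic-like restriction.
If $g$ fixed $0$ with multiplier $e^{2\pi i\alpha}$ and were linearizable there,
the straightening theorem \cite{DH} would give
a quadratic polynomial with a Siegel disc of rotation number $\alpha$.
This is impossible by \cite{Yoccoz95a}.

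\section{Uniform estimate for the width of linearizations}

\subsection{Preliminary}

\subsubsection{Univalent maps}

We use the same letter for a map on $B(a)$ and for its lift to the strip in $\CC$.
When a real number is specified as the rotation number, we choose the lift accordingly.
Any $g\in\UU(a)$ commutes with the complex conjugation.
Because it is injective, it preserves the sign of $\Im z$.
Its lift is also injective.
Hence, by the Koebe distortion theorem,
there exists $C_1>0$, depending only on $a$, such that
\begin{equation}
\label{eq;koebe}
 |g''/g'|\leq C_1,
 \qquad
 |\Sch(g)|\leq C_1
 \qquad\mbox{on $B(a/2)$.}
\end{equation}
Here, $\Sch$ denotes the Schwarzian derivative.
The same theorem, the equality $\int_{\TT}g'=1$ and the theorem of Hurwitz
show that $\UU(a)$ is compact for the locally uniform convergence.

Suppose that $\beta=\rot(g)$ is irrational.
A linearization of $g$ is an orientation preserving homeomorphism $k$ of $\TT$
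such that $k\circ T_{\beta}=g\circ k$.

\begin{lem}
\label{lem;injective}
Suppose that a linearization $k$ of $g\in\UU(a)$
extends to a holomorphic map $B(s)\to B(a)$.
Then, $k\circ T_{\beta}=g\circ k$ holds on $B(s)$,
and we have $k\in\UU(s)$ and $s\leq a$.
\end{lem}
\pf
The equation follows by analytic continuation.
The function $k(z)-z$ is periodic and holomorphic, and it is real on $\RR$.
So, the mean of $\Im k$ over the circle $\{\Im z=y\}$ is $y$.
This gives $s\leq a$.
Suppose that $k(z_1)=k(z_2)$ in $\CC/\ZZ$.
Applying the iterates of $g$ and using the density of the multiples of $\beta$,
we obtain $k(z_1+t)=k(z_2+t)$ for all $t\in\RR$.
Taking the means, we obtain $\Im z_1=\Im z_2$.
Then, $k(z+z_2-z_1)=k(z)$ holds on $B(s)$ by analytic continuation.
Because $k$ is injective on $\TT$, we have $z_1=z_2$ in $\CC/\ZZ$.
\hfill\qed

\subsubsection{Review on some classical theorems}

We shall use the following results.
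\begin{itemize}
\item
(Denjoy \cite{Denjoy})
Any $g\in\UU(a)$ with irrational rotation number has a linearization.
It is unique up to composition on the right with a rotation.
\item
(Arnold \cite{Arnold})
Let $\theta$ be a quadratic irrational number, and let $b>0$.
Suppose that $G_n\in\FF^{\omega}_{\theta}$ are holomorphic on $B(b)$
and converge to $T_{\theta}$ uniformly there.
Then, for large $n$, the linearizations of $G_n$ which fix $0$
extend holomorphically to $B(b/2)$,
and they converge to the identity uniformly there.
\item
(Ahlfors--Bers \cite{AB})
For any measurable $\mu$ on $\CC$ with $\|\mu\|_{\infty}<1$,
there exists a unique quasiconformal homeomorphism of $\CC$
which fixes $0$ and $1$, and whose Beltrami coefficient is $\mu$.
It tends to the identity locally uniformly when $\|\mu\|_{\infty}\to 0$.
Through $\CC/\ZZ\simeq\CC^{\ast}$, the same holds on the cylinder,
for homeomorphisms which fix $0$ and the two ends.
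\end{itemize}

\subsubsection{Approximation of the rotation number}
\label{subsection;beta}

We fix an irrational number $\alpha$ with convergents $p_n/q_n$.
We put $\gamma:=(1+\sqrt{5})/2$, and
\[
 \beta_n:=\frac{\gamma p_n+p_{n-1}}{\gamma q_n+q_{n-1}},
 \qquad
 \delta_n:=q_n\beta_n-p_n=\frac{\pm1}{\gamma q_n+q_{n-1}}.
\]
Each $\beta_n$ is a quadratic irrational number, and we have
\begin{equation}
\label{eq;delta}
 \frac{1}{3q_n}\leq|\delta_n|\leq\frac{1}{q_n},
 \qquad
 \Bigl|\beta_n-\frac{p_n}{q_n}\Bigr|\leq\frac{1}{q_n^2},
 \qquad
 q_{n-1}\beta_n-p_{n-1}=-\gamma\delta_n.
\end{equation}
In particular, $\beta_n\to\alpha$.
For $0\leq j<q_n$, the distance between $j\beta_n$ and $jp_n/q_n$ is at most $1/q_n$.
Hence, the points $j\beta_n\in\TT$ $(0\leq j<q_n)$ have the following properties.
\begin{description}
\item[(A1)]
Any point of $\TT$ is within distance $2/q_n$ of one of them.
\item[(A2)]
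For a positive integer $K$, an arc of length $K/q_n$ contains at most $K+3$ of them.
\end{description}

\subsection{Statement}

\begin{prop}
\label{prop;width}
Fix $a>0$ and $H>0$.
There exists $n_0$, depending only on $\alpha$, $a$ and $H$,
with the following property.
\begin{itemize}
\item
Let $n\geq n_0$, and let $g\in\UU(a)$ with $\rot(g)=\beta_n$.
Then, any linearization of $g$ extends to a holomorphic map $B(H/q_n)\to B(a)$.
\end{itemize}
\end{prop}

The proof occupies \S\ref{subsection;rescale}--\S\ref{subsection;proofwidth}.
Let $g_n\in\UU(a)$ be any maps with $\rot(g_n)=\beta_n$,
where $n$ runs over an infinite set.
It is enough to obtain the extension for infinitely many $n$.
So, we may assume that $g_n$ converges to some $g_{\infty}\in\UU(a)$.
We have $\rot(g_{\infty})=\alpha$.

\subsection{Rescaling of the iterates}
\label{subsection;rescale}

\subsubsection{Estimates on the circle}

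The periodic function $g_n^{q_n}(x)-x-p_n$ has no zero on $\RR$,
and it has the sign of $\delta_n$.
Let $x_n$ be a point at which its absolute value is minimal,
and let $\ell_n$ be its value at $x_n$.
Note that $(g_n^{q_n})'(x_n)=1$.
Let $k_n$ be the linearization of $g_n$ such that $k_n(0)=x_n$.

\begin{lem}
\label{lem;equi}
The sequence $k_n$ is equicontinuous.
\end{lem}
\pf
Let $\nu_n$ be the image of the Lebesgue measure by $k_n$, which is $g_n$-invariant.
If the claim fails, there exists a non-empty open arc $J$
such that $\nu_n(J)\to0$ along a subsequence.
By the theorem of Denjoy, every forward orbit of $g_{\infty}$ is dense.
So, there exists $N$ such that the arcs $g_{\infty}^{-j}(J)$ $(0\leq j<N)$ cover $\TT$.
The same holds for $g_n$ if $n$ is large.
We obtain $\nu_n(J)\geq1/N$, which is a contradiction.
\hfill\qed

\vspace{.1in}
We introduce the increasing homeomorphisms
\[
 \kappa_n(t):=\ell_n^{-1}\bigl(k_n(\delta_nt)-x_n\bigr)
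 \qquad(t\in\RR).
\]
Because $k_n(t+\delta_n)=g_n^{q_n}(k_n(t))-p_n$,
the choice of $x_n$ implies
$\kappa_n(0)=0$, $\kappa_n(1)=1$ and $\kappa_n(t+1)-\kappa_n(t)\geq1$.
Hence, for any positive integer $K$, we have
\[
 J_{n,K}:=\bigl[x_n-K|\ell_n|,\,x_n+K|\ell_n|\bigr]
 \subset k_n\bigl([-K/q_n,K/q_n]\bigr).
\]
By (A2), the arcs $g_n^j(J_{n,K})$ $(0\leq j<q_n)$
cover each point at most $2K+3$ times.
So, the sum of their lengths is at most $2K+3$.
By Lemma \ref{lem;equi}, the maximum of the lengths of
$g_n^j(J_{n,K})$ $(0\leq j\leq q_n)$ tends to $0$.

For $0\leq j\leq q_n$, we set
\[
 \lambda_{n,j}:=\ell_n\cdot(g_n^j)'(x_n),
 \qquad
 P_{n,j}(z):=\lambda_{n,j}^{-1}\bigl(g_n^j(x_n+\ell_nz)-g_n^j(x_n)\bigr).
\]
We have $P_{n,j}(0)=0$ and $P_{n,j}'(0)=1$.
By (\ref{eq;koebe}) and the bound for the sum of the lengths, we obtain
\begin{equation}
\label{eq;distortion}
 |\log P_{n,j}'|\leq C_1(2K+3)
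 \qquad\mbox{on $[-K,K]$.}
\end{equation}
In the case $K=1$, it shows that $|\lambda_{n,j}|$ is at most
$e^{5C_1}$ times the length of $g_n^j(J_{n,1})$.
Therefore,
\begin{equation}
\label{eq;eta}
 \max_{0\leq j\leq q_n}|\lambda_{n,j}|\longrightarrow0,
 \qquad
 \eta_n:=\sum_{0\leq j<q_n}\lambda_{n,j}^2\longrightarrow0.
\end{equation}

\subsubsection{Estimates on complex discs}

\begin{lem}
\label{lem;affine}
Fix $K>0$.
If $n$ is large, the points $g_n^j(x_n+\ell_nz)$ are defined and contained in $B(a/2)$
for all $|z|\leq K$ and $0\leq j\leq q_n$.
Moreover, $P_{n,j}(z)$ tends to $z$ uniformly for such $z$ and $j$.
\end{lem}
\pf
We set $w_{n,j}:=(P_{n,j}')^{-1/2}$ with $w_{n,j}(0)=1$.
Wherever the iterates are defined, we have
\begin{equation}
\label{eq;ode}
 w_{n,j}''=-\frac12\Sch(P_{n,j})\,w_{n,j},
 \qquad
 \Sch(P_{n,j})(z)=\sum_{m<j}
 \Sch(g_n)\bigl(g_n^m(x_n+\ell_nz)\bigr)\,\lambda_{n,m}^2\,P_{n,m}'(z)^2.
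\end{equation}

Let us first consider a real interval $[-L,L]$, where $L$ is a positive integer.
By (\ref{eq;koebe}), (\ref{eq;distortion}) and (\ref{eq;ode}),
there exists $C_2>0$, depending only on $a$ and $L$, such that
$|w_{n,j}(t)-1-w_{n,j}'(0)t|\leq C_2\eta_n$ on $[-L,L]$.
Because $w_{n,j}(\pm L)>0$, we obtain $L|w_{n,j}'(0)|\leq1+C_2\eta_n$.
Since $L$ is arbitrary, it follows that
\[
 \epsilon_n:=\max_{0\leq j\leq q_n}|w_{n,j}'(0)|\longrightarrow0.
\]

We now prove, by induction on $j$,
that $P_{n,j}$ is defined on $\{|z|\leq K\}$ and satisfies $|P_{n,j}'|\leq2$ there.
It is clear for $j=0$.
Note that the claim for $j$ implies
$|\Im g_n^j(x_n+\ell_nz)|\leq2K|\lambda_{n,j}|$,
which is smaller than $a/2$ for large $n$ by (\ref{eq;eta}).
Suppose that the claim holds for all $m<j$.
Then, $P_{n,j}$ is defined on the disc, its derivative has no zero,
and (\ref{eq;ode}) gives $|\Sch(P_{n,j})|\leq4C_1\eta_n$.
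Integrating the differential equation twice along the radii, we obtain
\[
 \sup_{|z|\leq K}|w_{n,j}-1|
 \leq K\epsilon_n+C_1K^2\eta_n\sup_{|z|\leq K}|w_{n,j}|.
\]
Hence, $\sup|w_{n,j}-1|$ is bounded by a quantity
which is independent of $j$ and tends to $0$.
For large $n$, it implies $|P_{n,j}'|\leq2$, and the induction proceeds.
The same bound gives the convergence.
\hfill\qed

\subsection{Proof of Proposition \ref{prop;width}}
\label{subsection;proofwidth}

\subsubsection{The rescaled linearizations}

\begin{lem}
\label{lem;kappa}
Fix a disc centred at $0$.
If $n$ is large, $\kappa_n$ extends holomorphically to it,
and the extensions converge to the identity uniformly.
\end{lem}
\pf
We consider the maps
\[
 F_n(z):=\frac{g_n^{q_n}(x_n+\ell_nz)-p_n-x_n}{\ell_n},
 \qquad
 G_n(z):=\frac{g_n^{q_{n-1}}(x_n+\ell_nz)-p_{n-1}-x_n}{\ell_n}.
\]
By (\ref{eq;delta}), we have the following on $\RR$:
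\begin{equation}
\label{eq;pair}
 F_n(\kappa_n(t))=\kappa_n(t+1),
 \qquad
 G_n(\kappa_n(t))=\kappa_n(t-\gamma).
\end{equation}
In particular, $F_n$ and $G_n$ commute on $\RR$.
Because $(g_n^{q_n})'(x_n)=1$, we have $F_n=1+P_{n,q_n}$.
By Lemma \ref{lem;affine}, $F_n(z)$ converges to $z+1$ locally uniformly on $\CC$.
It implies $\kappa_n(m)\to m$ for each integer $m$.
So, $G_n(0)=\kappa_n(-\gamma)$ is contained in $[-3,0]$ for large $n$.
We also have
\[
 G_n=G_n(0)+G_n'(0)P_{n,q_{n-1}},
 \qquad
 G_n(1)-G_n(0)=F_n(G_n(0))-G_n(0)\longrightarrow1.
\]
Hence, $G_n'(0)\to1$, and
$G_n(z)-z-G_n(0)$ converges to $0$ locally uniformly on $\CC$.

Take any $K\geq16$.
By Lemma \ref{lem;fatou} below,
there exist injective holomorphic maps $\psi_n$ on $\Delta(K)$,
real on the real axis, such that
$\psi_n(0)=0$, $\psi_n\to\id$ and $\psi_n(z+1)=F_n(\psi_n(z))$.
For large $n$, the map $\widetilde G_n:=\psi_n^{-1}\circ G_n\circ\psi_n$
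is defined on $\Delta(K-4)$,
which contains the rectangle $\{|\Re z|\leq2,\ |\Im z|\leq K/2\}$.
It commutes with $z\mapsto z+1$.
So, it induces a holomorphic map on $B(K/2)$,
and $\widetilde G_n(z)-z-G_n(0)$ converges to $0$ uniformly there.

We set $\widetilde\kappa_n:=\psi_n^{-1}\circ\kappa_n$ on $[-K/2,K/2]$.
By (\ref{eq;pair}), it induces a homeomorphism of $\TT$ which fixes $0$
and satisfies $\widetilde\kappa_n\circ T_{-\gamma}=\widetilde G_n\circ\widetilde\kappa_n$.
Thus, $\rot(\widetilde G_n)=-\gamma$.
In particular, $\widetilde G_n(x)-x$ takes the value $-\gamma$ at some real point,
and hence $\widetilde G_n$ converges to $T_{-\gamma}$ uniformly on $B(K/2)$.
By the theorem of Arnold,
$\widetilde\kappa_n$ extends to $B(K/4)$ and converges to the identity.
Then, $\psi_n\circ\widetilde\kappa_n$ is the desired extension of $\kappa_n$
to $\Delta(K/4)$.
\hfill\qed

\subsubsection{End of the proof of Proposition \ref{prop;width}}

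We put $K:=3(H+2)$.
For $0\leq j<q_n$ and for real $z$, we have
\[
 k_n(j\beta_n+\delta_nz)=g_n^j\bigl(x_n+\ell_n\kappa_n(z)\bigr).
\]
By Lemma \ref{lem;affine} and Lemma \ref{lem;kappa},
if $n$ is large, the right hand side is holomorphic on $\Delta(K)$ for all these $j$,
with values in $B(a/2)$.
Hence, $k_n$ extends to the discs with centres $j\beta_n$
and radius $K|\delta_n|\geq(H+2)/q_n$.
The extensions agree on the overlaps, because the centres are real.
By (A1), the discs cover $B(H/q_n)$.
Any other linearization differs from $k_n$ by a rotation.
This proves Proposition \ref{prop;width}.
\hfill\qed

\subsection{Appendix: Maps close to a translation}

We used the following standard construction from the theory of renormalization.
(See \cite{Yoccoz95a,Yoccoz02}.)

\begin{lem}
\label{lem;fatou}
Let $F_n$ be holomorphic maps, real on the real axis,
whose domains exhaust $\CC$ and which converge to $z+1$ locally uniformly.
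Fix $K>0$.
For large $n$, there exist injective holomorphic maps $\psi_n:\Delta(K)\to\CC$,
real on the real axis, such that
$\psi_n(0)=0$, $\psi_n\to\id$ uniformly,
and $\psi_n(z+1)=F_n(\psi_n(z))$ whenever $z,z+1\in\Delta(K)$.
\end{lem}
\pf
Take an integer $N>K+1$.
For $0\leq x\leq1$ and $|y|<N$, we set $L_n(x+iy):=(1-x)iy+xF_n(iy)$.
We extend it to the square $\{|x|<N,\ |y|<N\}$ by the rule $L_n(z+1)=F_n(L_n(z))$.
The maps $L_n$ are continuous and piecewise smooth,
and they converge to the identity together with their first derivatives.
So, they are quasiconformal embeddings for large $n$.
Their Beltrami coefficients $\mu_n$ are $1$-periodic and tend to $0$ uniformly.
We extend $\mu_n$ periodically to $\{|y|<N\}$, and by $0$ to $\CC$.
Let $\Phi_n$ be the corresponding quasiconformal homeomorphism fixing $0$ and $1$.
By the uniqueness, it commutes with the complex conjugation.
The map $\Phi_n\circ T_1\circ\Phi_n^{-1}$ is an automorphism of $\CC$
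which has no fixed point and sends $0$ to $1$.
So, it is $T_1$.
Then, $\psi_n:=L_n\circ\Phi_n^{-1}$ has the required properties.
\hfill\qed

\section{Invariant curves of a prescribed height}

\subsection{Statement}

Let $f\in\UU(r_0)$ with $\rot(f)=\alpha$.
The function $c\mapsto\rot(f+c)$ on $\RR$ is continuous and non-decreasing,
and it takes each irrational value only once. (See \cite{Herman79}.)
Hence, there exist real numbers $c_n\to0$ such that
$f_n:=f+c_n\in\UU(r_0)$ has rotation number $\beta_n$.
Let $h_n$ be a linearization of $f_n$.

\begin{prop}
\label{prop;ring}
Fix $0<r_1<r_0$ and $H>0$.
For any sufficiently large $n$, there exists $y_n>0$ such that the following holds.
\begin{itemize}
\item
$h_n$ extends to an injective holomorphic map $B(y_n+H/q_n)\to B(r_0)$.
\item
The maximum of $\Im h_n$ on $\{\Im z=y_n\}$ is $r_1$.
\item
We have $|h_n'|\leq2r_0q_n/H$ on $\{|\Im z|\leq y_n\}$.
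\end{itemize}
\end{prop}

We do not claim a lower bound for $y_n$ which is independent of $n$.
What matters is the extra width $H/q_n$.

\subsection{Proof of Proposition \ref{prop;ring}}

We put $a:=r_0-r_1$, and we take $n\geq n_0$ as in Proposition \ref{prop;width}.
Let $s$ be the largest number such that $h_n$ extends to a holomorphic map $B(s)\to B(r_0)$.
We have $s\geq H/q_n$ by Proposition \ref{prop;width}, because $f_n\in\UU(a)$.
By Lemma \ref{lem;injective}, we have $s\leq r_0$ and $h_n\in\UU(s)$.
For $0\leq y<s$, let $m(y)$ denote the maximum of $\Im h_n$ on $\{\Im z=y\}$.

\begin{lem}
\label{lem;external}
If $0<y<s$ and $m(y)\leq r_1$, we have $y+H/q_n\leq s$.
\end{lem}
\pf
The set $\Gamma:=h_n(\{\Im z=y\})$ is an analytic Jordan curve
in $\{0<\Im z\leq r_1\}$, homotopic to $\TT$.
Let $\Omega$ be the component of $(\CC/\ZZ)\setminus\Gamma$ above $\Gamma$.
We take a conformal isomorphism
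$\varphi:\{z\in\CC/\ZZ\mid\Im z>0\}\to\Omega$ which preserves the upper end.
It extends analytically to $\TT$.
The harmonic function $\Im\varphi(z)-\Im z$ is bounded,
and its boundary values are at most $r_1$.
Hence, $\Im\varphi(z)\leq\Im z+r_1$, and
\[
 \varphi\bigl(\{0<\Im z<a\}\bigr)\subset\Omega\cap B(r_0).
\]

The closed annulus between $\TT$ and $\Gamma$ is $h_n(\{0\leq\Im z\leq y\})$,
and $f_n$ maps it onto itself.
Because $f_n$ is injective and preserves the sign of $\Im z$,
we obtain $f_n(\Omega\cap B(r_0))\subset\Omega$.
So, $g:=\varphi^{-1}\circ f_n\circ\varphi$ is defined and injective
on $\{0\leq\Im z<a\}$, with values in $\{\Im z\geq0\}$, and it preserves $\TT$.
By the reflection principle, it extends to an element of $\UU(a)$.
Note that $a$ is independent of the shape of $\Gamma$.

The map $k(t):=\varphi^{-1}(h_n(t+iy))$ on $\TT$ satisfies $k\circ T_{\beta_n}=g\circ k$.
Thus, $\rot(g)=\beta_n$, and $k$ is a linearization of $g$.
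By Proposition \ref{prop;width} and Lemma \ref{lem;injective},
it extends to an element of $\UU(H/q_n)$ with values in $B(a)$.
Then, $\varphi(k(z-iy))$ is a holomorphic continuation of $h_n$
to $\{y\leq\Im z<y+H/q_n\}$ with values in $B(r_0)$.
We continue $h_n$ in the lower half by the symmetry.
\hfill\qed

\vspace{.1in}
By Lemma \ref{lem;external}, we have $m(y)>r_1$ for $y=s-H/(2q_n)$.
Because $m$ is continuous and $m(0)=0$,
there exists $0<y_n<s$ such that $m(y_n)=r_1$.
Applying Lemma \ref{lem;external} again, we obtain $y_n+H/q_n\leq s$.
This gives the first two claims.
If $|\Im z|\leq y_n$, the harmonic function $\Im h_n$ is bounded by $r_0$ in absolute value
on the disc with centre $z$ and radius $H/q_n$.
The gradient estimate for harmonic functions gives the third claim.
\hfill\qed

\section{Approximation of circle diffeomorphisms}

\subsection{Statements}

Let $f\in\UU(r_0)$ with $\rot(f)=\alpha$. We fix $0<r<r_0$.

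\begin{thm}
\label{thm;main}
Let $\theta_n$ be any real numbers such that $|\theta_n-p_n/q_n|\leq q_n^{-2}$.
For large $n$, there exist $g_n\in\UU(r)$, $s_n>0$ and $\chi_n\in\UU(s_n)$
with the following properties.
\begin{itemize}
\item
$g_n$ converges to $f$ uniformly on $B(r)$.
\item
$\chi_n(B(s_n))$ is contained in $B(r)$, but it is not relatively compact in $B(r)$.
\item
$\chi_n\circ T_{\theta_n}=g_n\circ\chi_n$ holds on $B(s_n)$.
\end{itemize}
\end{thm}

Theorem \ref{thm;intro1} is the case $\theta_n=\alpha$.
We obtain the periodic approximations by taking $\theta_n=p_n/q_n$.

\begin{thm}
\label{thm;insert}
Let $G_k\in\UU(r_0)$ converge to $T_{\alpha}$ uniformly on $B(r_0)$.
Take any $\epsilon>0$.
For any sufficiently large $k$, there exists $g\in\UU(r)$
which is analytically conjugate to $G_k$ on $\TT$,
and which satisfies $|g-f|<\epsilon$ on $B(r)$.
\end{thm}

\subsection{Surgery in a sector}
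\label{subsection;surgery}

We give the construction which is common to the two proofs.
Let $F\in\UU(b)$.
Let $h\in\UU(s)$ be a map with values in $B(b)$
such that $h\circ T_{\beta}=F\circ h$ for a real number $\beta$.
We take $0<y<s$, $0<r_2<b$ and a closed arc $I\subset\TT$.
Let $\sigma$ be a bi-Lipschitz, orientation preserving embedding
of a neighbourhood of $\overline{B(y)}$ into $\CC/\ZZ$.
We assume that it commutes with the complex conjugation
and restricts to an orientation preserving homeomorphism of $\TT$.
Let $G$ be an injective holomorphic map on a neighbourhood of $\sigma(\overline{B(y)})$,
preserving $\TT$,
such that $E:=\sigma^{-1}\circ G\circ\sigma$ is defined on $\overline{B(y)}$.
We impose the following conditions.
\begin{description}
\item[(S1)]
$\Im h(x+iy)>r_2$ for any $x\in I$.
\item[(S2)]
$E(z)=z+\beta$ for any $z\in B(y)$ with $\Re z\notin I$.
\item[(S3)]
$E(z)\in B(y)$ for any $z\in B(y)$ with $h(z)\in B(r_2)$.
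\end{description}

We set $A:=h(B(y))$, and we define $\widetilde F:B(r_2)\to\CC/\ZZ$ by
\[
 \widetilde F:=
 \left\{
 \begin{array}{ll}
 h\circ E\circ h^{-1} & \mbox{on $B(r_2)\cap A$,}\\
 F & \mbox{on $B(r_2)\setminus A$.}
 \end{array}
 \right.
\]
Let $\mu$ be the Beltrami coefficient of $\sigma\circ h^{-1}$ on $A$,
extended by $0$ to $\CC/\ZZ$.
Its sup norm is that of the Beltrami coefficient of $\sigma$ on $B(y)$.
Let $\Phi$ be the normalized quasiconformal homeomorphism of $\CC/\ZZ$
associated with $\mu$.
It commutes with the complex conjugation, and hence it preserves $\TT$.

\begin{lem}
\label{lem;surgery}
The map $g:=\Phi\circ\widetilde F\circ\Phi^{-1}$ is holomorphic on $\Phi(B(r_2))$.
The map $\chi:=\Phi\circ h\circ\sigma^{-1}$ is holomorphic and injective on $\sigma(B(y))$.
Both preserve $\TT$, and we have $\chi\circ G=g\circ\chi$ near $\TT$.
\end{lem}
\pf
Let $Z$ be the image by $h$ of the compact set $\{\Re z\in I,\ |\Im z|\leq y\}$.
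By (S1) and the symmetry, $Z\cap B(r_2)$ is contained in $A$.
So, $B(r_2)$ is the union of the open sets $B(r_2)\cap A$ and $B(r_2)\setminus Z$.
By (S2), we have $\widetilde F=F$ on the second one.
Hence, $\widetilde F$ is continuous and locally quasiconformal.

Let us check that $\widetilde F$ preserves the conformal structure given by $\mu$.
By (S3), it maps $B(r_2)\cap A$ into $A$,
and we have $(\sigma\circ h^{-1})\circ\widetilde F=G\circ(\sigma\circ h^{-1})$ there.
Because $G$ is holomorphic, the claim holds on this set.
Because $F$ is injective and $F(A)=A$,
the set $B(r_2)\setminus A$ is mapped into the complement of $A$.
The map $\widetilde F$ is holomorphic near each point of this set,
and $\mu$ vanishes at the point and at its image.
So, the claim holds on this set too.

Therefore, $g$ is locally quasiconformal with vanishing Beltrami coefficient,
i.e., it is holomorphic.
The same holds for $\chi$ by the definition of $\mu$.
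The last claims are immediate from the formulas.
\hfill\qed

\subsection{Proof of Theorem \ref{thm;main}}
\label{subsection;proofmain}

We fix $r<r_2<r_1<r_0$.
We can choose a sequence $H_n\to\infty$ which increases so slowly that
the conclusion of Proposition \ref{prop;ring} holds for $n$ with $H=H_n$,
for all large $n$.
We may assume $H_n\geq16$.
We take $\xi_n\in\TT$ such that $\Im h_n(\xi_n+iy_n)=r_1$, and we set
\[
 I_n:=\bigl\{x\in\TT\ \big|\ \dist(x,\xi_n)\leq2H_n^{1/2}/q_n\bigr\}.
\]

\subsubsection{Change of the rotation number on an arc}

\begin{lem}
\label{lem;sigma}
There exists a function $u_n:\TT\to\RR$
with Lipschitz constant at most $2H_n^{-1/2}$ and with $|u_n|\leq4/q_n$,
such that $\sigma_n(x):=x+u_n(x)$ satisfies
\[
 \sigma_n(x+\beta_n)=\sigma_n(x)+\theta_n
 \qquad(x\notin I_n).
\]
\end{lem}
\pf
We put $\Lambda:=q_n^2H_n^{-1/2}$,
and we consider the following substitute for the time needed to reach $\xi_n$:
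\[
 \tau(x):=\min_{j\in\ZZ_{\geq0}}\bigl(j+\Lambda\dist(x+j\beta_n,\xi_n)\bigr).
\]
It is $\Lambda$-Lipschitz.
By (A1), we have $0\leq\tau\leq q_n+2\Lambda/q_n\leq2q_n$.
If $x\notin I_n$, the term with $j=0$ is larger than $2q_n$.
So, the minimum is attained at some $j\geq1$, and we have $\tau(x)=1+\tau(x+\beta_n)$.
By (\ref{eq;delta}), we have $|\beta_n-\theta_n|\leq2q_n^{-2}$.
Hence, $u_n:=(\beta_n-\theta_n)\tau$ has the required properties.
\hfill\qed

\vspace{.1in}
We extend $\sigma_n$ to $\CC/\ZZ$ by $\sigma_n(x+iy):=\sigma_n(x)+iy$.
It is a bi-Lipschitz homeomorphism which preserves $\Im z$.
Its Beltrami coefficient is at most $2H_n^{-1/2}$ in absolute value.
The map $E_n:=\sigma_n^{-1}\circ T_{\theta_n}\circ\sigma_n$ also preserves $\Im z$,
and it satisfies
\begin{equation}
\label{eq;E}
 |E_n-T_{\beta_n}|\leq|\theta_n-\beta_n|+2\sup|u_n|\leq10/q_n.
\end{equation}

\subsubsection{End of the proof of Theorem \ref{thm;main}}

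We apply \S\ref{subsection;surgery} to
$(F,h,y,I,\sigma,G)=(f_n,h_n,y_n,I_n,\sigma_n,T_{\theta_n})$.
By the estimate for $h_n'$ in Proposition \ref{prop;ring}, we have
\[
 \Im h_n(x+iy_n)\geq r_1-\frac{2r_0q_n}{H_n}\cdot\frac{2H_n^{1/2}}{q_n}
 =r_1-4r_0H_n^{-1/2}
 \qquad(x\in I_n).
\]
So, (S1) holds for large $n$.
We obtain (S2) from Lemma \ref{lem;sigma}.
The condition (S3) holds because $E_n$ preserves $\Im z$.
Let $\widetilde f_n$, $\Phi_n$, $g_n$ and $\chi_n$ be the resulting maps.

By (\ref{eq;E}) and the same estimate for $h_n'$, we have the following on $B(r_2)$:
\[
 |\widetilde f_n-f|\leq20r_0H_n^{-1}+|c_n|\longrightarrow0.
\]
The Beltrami coefficients of $\Phi_n$ tend to $0$ uniformly.
Hence, $\Phi_n$ and $\Phi_n^{-1}$ converge to the identity locally uniformly.
It follows that the holomorphic maps $g_n$ converge to $f$
uniformly on any compact subset of $B(r_2)$.
Because $f$ is injective on $B(r_2)$, we have $g_n\in\UU(r)$ for large $n$.

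We have $\chi_n\in\UU(y_n)$.
Its image is $\Phi_n(h_n(B(y_n)))$, which is not contained in $B(r)$ for large $n$,
because $r_1>r$.
Let $s_n<y_n$ be the largest number such that $\chi_n(B(s_n))\subset B(r)$.
Then, the second property holds.
The equality $\chi_n\circ T_{\theta_n}=g_n\circ\chi_n$
holds near $\TT$ by Lemma \ref{lem;surgery},
and hence on $B(s_n)$.
This proves Theorem \ref{thm;main}.
\hfill\qed

\subsection{Proof of Theorem \ref{thm;insert}}
\label{subsection;proofinsert}

We fix $r<r_2<b<r_0$.
By Theorem \ref{thm;main} with $\theta_n=\alpha$,
there exist $F\in\UU(b)$ and $h\in\UU(s)$ such that
$|F-f|<\epsilon/2$ on $B(b)$, that $h\circ T_{\alpha}=F\circ h$,
and that $h(B(s))\subset B(b)$ is not relatively compact in $B(b)$.
We have $s\leq b$ by Lemma \ref{lem;injective}.
We can choose $0<y<s$ and a closed arc $I$ with non-empty interior
for which (S1) holds.
These data are independent of $k$.

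We take a smooth function $\rho:\TT\to[0,1]$
which is $1$ outside $I$ and $0$ on a non-empty open arc.
There exists $N$ such that, for any $x\in\TT$,
$\rho$ vanishes at one of the points $x+j\alpha$ $(0\leq j<N)$.
For large $k$, the inverse $G_k^{-1}$ is defined on a fixed neighbourhood of
$\overline{B(b)}$, and it converges to $T_{-\alpha}$ there.
Working with the lifts, we define maps $\sigma_{k,m}$ $(0\leq m\leq N+1)$ on $B(s)$
by $\sigma_{k,0}:=\id$ and
\[
 \sigma_{k,m+1}(z):=
 \rho(\Re z)\,G_k^{-1}\bigl(\sigma_{k,m}(z+\alpha)\bigr)
 +\bigl(1-\rho(\Re z)\bigr)z.
\]
By induction on $m$, they are defined for large $k$,
they commute with the complex conjugation and with $z\mapsto z+1$,
and they converge to the identity in the $C^1$-norm when $k\to\infty$.
If $\rho(\Re z+j\alpha)=0$, the value $\sigma_{k,m}(z)$ is the same for all $m>j$.
Hence, $\sigma_k:=\sigma_{k,N}$ is equal to $\sigma_{k,N+1}$.
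In particular,
\[
 G_k(\sigma_k(z))=\sigma_k(z+\alpha)\qquad(\Re z\notin I).
\]

For large $k$, the map $\sigma_k$ is a bi-Lipschitz embedding,
and $E_k:=\sigma_k^{-1}\circ G_k\circ\sigma_k$ is defined on $\overline{B(y)}$.
It satisfies (S2) with $\beta=\alpha$, and it converges to $T_{\alpha}$ uniformly.
By (S1), the set
\[
 \bigl\{z\in\overline{B(y)}\ \big|\ \Re z\in I,\ |\Im h(z)|\leq r_2\bigr\}
\]
is a compact subset of $B(y)$.
So, $E_k$ maps it into $B(y)$ for large $k$.
Together with (S2), this gives (S3).

By Lemma \ref{lem;surgery}, we obtain holomorphic maps
which are analytically conjugate to $G_k$ on $\TT$.
When $k\to\infty$, the corresponding maps $\widetilde F$ converge to $F$,
and the Beltrami coefficients tend to $0$ uniformly.
As in \S\ref{subsection;proofmain},
our maps converge to $F$ uniformly on any compact subset of $B(r_2)$,
and they belong to $\UU(r)$ for large $k$.
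This proves Theorem \ref{thm;insert}.
\hfill\qed

\section{Approximation of maps with an indifferent fixed point}

\subsection{Statements}

Let $f:\Delta(r_0)\to\CC$ be an injective holomorphic map
with $f(0)=0$ and $f'(0)=e^{2\pi i\alpha}$.
Let $G$ be any holomorphic germ with $G(0)=0$ and $G'(0)=e^{2\pi i\alpha}$.

\begin{thm}
\label{thm;germ}
For any $0<r<r_0$, the map $f$ is a uniform limit on $\Delta(r)$
of injective holomorphic maps which fix $0$,
and whose germs at $0$ are holomorphically conjugate to $G$.
\end{thm}

If $g$ is such a map, $g(r\zeta)/r$ belongs to $\mathcal S_{\alpha}$.
Taking $r_0=1$ and letting $r\to1$, we obtain the following.

\begin{cor}
\label{cor;germ}
The elements whose germs are conjugate to $G$ are dense in $\mathcal S_{\alpha}$.
\hfill\qed
\end{cor}

\subsection{Proof of Theorem \ref{thm;germ}}

\subsubsection{Invariant curves of a prescribed size}

We set $f_n:=e^{2\pi i(\beta_n-\alpha)}f$.
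Because $\beta_n$ is Diophantine,
the theorem of Siegel \cite{Siegel} gives a germ $h_n$ such that
$h_n(0)=0$, $h_n'(0)=1$ and $h_n(e^{2\pi i\beta_n}\zeta)=f_n(h_n(\zeta))$.

\begin{lem}
\label{lem;disc}
Fix $0<r_1<r_0$ and $H>0$.
For any sufficiently large $n$, there exists $y_n>0$ such that
$h_n$ extends to an injective holomorphic map
$\Delta(y_ne^{2\pi H/q_n})\to\Delta(r_0)$,
and that the maximum of $|h_n|$ on $\{|\zeta|=y_n\}$ is $r_1$.
\end{lem}
\pf
Let $s$ be the largest number such that $h_n$ extends to
a holomorphic map $\Delta(s)\to\Delta(r_0)$.
We have $s\leq r_0$ by the Schwarz lemma.
The extension is injective.
Indeed, $h_n(\zeta_1)=h_n(\zeta_2)$ implies $h_n(c\zeta_1)=h_n(c\zeta_2)$ for $|c|=1$,
hence for $|c|\leq1$, and we can differentiate at $c=0$.

Suppose that $0<y<s$, and that $\Gamma:=h_n(\{|\zeta|=y\})$
is contained in $\overline{\Delta(r_1)}$.
Let $\varphi$ be a conformal isomorphism from $\{|\zeta|>1\}$ onto the exterior of $\Gamma$
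which fixes $\infty$.
The maximum principle gives $|\varphi(\zeta)|\leq r_1|\zeta|$.
The map $f_n$ is injective, and it maps the closed disc bounded by $\Gamma$ onto itself.
So, $\varphi^{-1}\circ f_n\circ\varphi$ is defined and injective on $\{1\leq|\zeta|<r_0/r_1\}$.
In the coordinate $\zeta=e^{2\pi iz}$, it extends by reflection to an element of $\UU(a)$,
where $a:=(2\pi)^{-1}\log(r_0/r_1)$.
The map $\varphi^{-1}(h_n(y\zeta))$ on the unit circle is a linearization of it.
As in Lemma \ref{lem;external},
Proposition \ref{prop;width} gives $ye^{2\pi H/q_n}\leq s$ if $n\geq n_0$.
Hence, $\Gamma$ is not contained in $\overline{\Delta(r_1)}$ when $y$ is close to $s$,
and we obtain $y_n$ by continuity.
\hfill\qed

\subsubsection{The surgery}

The construction in \S\ref{subsection;surgery} has the following variant.
We replace $\CC/\ZZ$ with $\CC$, the annuli $B(\cdot)$ with the discs $\Delta(\cdot)$,
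and $\Re z$ with $\arg(\zeta)/2\pi$.
All maps are assumed to fix $0$, and no symmetry is imposed.
The condition (S1) becomes $|h(ye^{2\pi ix})|>r_2$ $(x\in I)$,
and $\Phi$ is normalized to fix $0$ and $1$.
The proof of Lemma \ref{lem;surgery} shows that $g$ is holomorphic on $\Phi(\Delta(r_2))$,
and that $\chi$ conjugates the germ of $G$ to that of $g$.
We shall describe $\sigma$ in the coordinate $z$ given by $\zeta=ye^{2\pi iz}$,
in which $\Delta(y)\setminus\{0\}$ is the half cylinder $\{\Im z>0\}$.

\subsubsection{End of the proof of Theorem \ref{thm;germ}}

Let us first consider the case where $G$ is the rotation.
We fix $r<r_2<r_1<r_0$.
We apply Lemma \ref{lem;disc} with a slowly increasing sequence $H_n\to\infty$.
The function $\widehat h_n(z):=h_n(y_ne^{2\pi iz})$ is holomorphic
on $\{\Im z>-H_n/q_n\}$, and it is bounded by $r_0$.
By the Cauchy estimate, we have $|\widehat h_n'|\leq r_0q_n/H_n$ on $\{\Im z\geq0\}$.
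We take $\xi_n\in\TT$ such that $|\widehat h_n(\xi_n)|=r_1$,
and we define $I_n$ and $\sigma_n$ as in \S\ref{subsection;proofmain},
with $\theta_n=\alpha$.
Then, $|\widehat h_n|\geq r_1-2r_0H_n^{-1/2}$ holds on $I_n$.
So, the conditions (S1)--(S3) are satisfied for large $n$.
By (\ref{eq;E}), the modified map differs from $f_n$ by at most $10r_0/H_n$.
The Beltrami coefficients tend to $0$.
Hence, the surgery gives injective holomorphic maps on $\Delta(r)$
which converge to $f$, and which are linearizable at $0$ with multiplier $e^{2\pi i\alpha}$.
As before, the linearizing map sends some disc centred at $0$
onto a subset of $\Delta(r)$ which is not relatively compact in $\Delta(r)$.

Let us consider a general $G$.
We fix $r<r_2<b<r_0$.
By the previous case, we can approximate $f$ on $\Delta(b)$
by an injective map $F$ with a linearizing map $h:\Delta(s)\to\Delta(b)$,
for which (S1) holds with some $y<s$ and some arc $I$ with non-empty interior.
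We set $G_k(\zeta):=kG(\zeta/k)$, which is conjugate to $G$.
In the coordinate $z$, the maps $G_k^{\pm1}$ converge to $T_{\pm\alpha}$,
together with their derivatives,
uniformly on any half cylinder $\{\Im z>-c\}$.
So, the recursion in \S\ref{subsection;proofinsert} defines maps $\sigma_k$
on the half cylinder corresponding to $\Delta(s)\setminus\{0\}$,
which converge to the identity in the $C^1$-norm and satisfy (S2).
In the coordinate $\zeta$, they extend to bi-Lipschitz embeddings which fix $0$.
By (S1), the points $z$ such that $\Im z\geq0$, $\Re z\in I$ and
$|h(ye^{2\pi iz})|\leq r_2$ satisfy $\Im z\geq c'$ for some $c'>0$.
Hence, (S3) holds for large $k$.
The surgery gives holomorphic maps whose germs are conjugate to $G$,
and which converge to $F$ uniformly on any compact subset of $\Delta(r_2)$.
They are injective on $\Delta(r)$ for large $k$.
This proves Theorem \ref{thm;germ}.
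\hfill\qed

\end{document}
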